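\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Iso}{Iso}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
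\numberwithin{equation}{section}

\title{\bf On the classification of planar bodies\\ that float in every position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the solutions of the planar case of Ulam's floating body problem for almost every perimetral density, and for every rational one other than $1/2$. For each such value, the convex bodies that float in every position are real analytic, their curvatures are algebro-geometric potentials of the mKdV hierarchy, and they are exactly the convex members of finitely many compact isospectral families. For almost every rotation number, the algebro-geometric property holds for all closed bicycle curves, convex or not. As in the work of Cerezo, Fern\'andez and Mira on Serrin domains, the hierarchy produces a sequence of Jacobi fields. Here the Jacobi operator is not elliptic and has small divisors. We show that its kernel is finite dimensional by proving a quantitative Sard theorem in infinite dimensions.
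\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{The problem}
Problem 19 of the Scottish Book \cite{Sc}, due to Ulam, asks if a homogeneous solid that floats in equilibrium in every position must be a ball. The planar version concerns a convex body $K\subset\R^2$ and a density $\delta\in(0,1)$. One says that $K$ \emph{floats in every position} if, whenever a line cuts from $K$ a cap of area $\delta|K|$, the vector joining the centroids of $K$ and of the cap is orthogonal to that line. All these caps then contain the same fraction $\rho$ of the perimeter, called the \emph{perimetral density}. Passing to the complementary caps replaces $\rho$ by $1-\rho$.

For $\rho=1/2$, Auerbach \cite{Au} found a family of solutions that depends on an arbitrary function. The counterexamples of Ryabogin \cite{Ry} in higher dimensions also have density $1/2$. For $\rho\ne1/2$, research has followed two directions. One is rigidity at particular values. The disk is the only solution for $\rho=1/3$, $1/4$, $1/5$, $2/5$ (see \cite{BMO,Ta1} and also \cite{AK}), for $\rho=1/6$ \cite{AKZ1}, and, among centrally symmetric bodies, for $\rho=1/8$, $3/8$ \cite{AKZ2}. The other direction is the construction of examples. Wegner \cite{We1,We2} found one-parameter families of solutions with dihedral symmetry, given by elliptic functions, along which $\rho$ varies. They issue from the disk at the roots of $\tan(n\pi\rho)=n\tan(\pi\rho)$, and these roots form a dense set.

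The boundary of a floating body belongs to the following class of curves, which also arises in the study of tire tracks.

\begin{definition}
Let $\gamma:\R/2\pi\Z\to\R^2$ be a closed curve parametrized by arc length, with curvature $\kappa\in L^2$. We say that $\gamma$ is a \emph{bicycle curve} with \emph{rotation number} $\rho\in(0,1)$ if the chord from $\gamma(s)$ to $\gamma(s+2\pi\rho)$ has constant length $\ell>0$ and is parallel to the velocity of its midpoint.
\end{definition}

These curves, also called Zindler curves, may have self-intersections. We are interested in two problems.

\begin{enumerate}
\item[{\bf (I)}] \emph{Describe the convex bodies that float in every position with perimetral density $\rho\neq1/2$.}
\item[{\bf (II)}] \emph{Describe all planar bicycle curves.}
\end{enumerate}

Problem {\bf (I)} was posed, in terms of convex bicycle curves, by Tabachnikov \cite[Problem 2]{Ta1}, and it is still described as open in \cite{MR}. Problem {\bf (II)} is raised by Bor, Levi, Perline and Tabachnikov in the introduction of \cite{BLPT}. To our knowledge, no answer to either of them has been published for any irrational $\rho$.

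\subsection{Statement of the results}
The focusing modified Korteweg--de Vries (mKdV) hierarchy is a sequence of differential polynomials
$$Q_0[\kappa]=\kappa,\qquad Q_1[\kappa]=-\kappa''-\tfrac12\kappa^3,\qquad\dots$$
whose definition is recalled in Section \ref{sec:rec}. A smooth function $\kappa$ is an \emph{algebro-geometric potential} if there are an integer $\m\geq0$ and real constants $c_j$ such that
\begin{equation}\label{ag}
Q_\m[\kappa]+\sum_{j<\m}c_jQ_j[\kappa]={\rm const}.
\end{equation}
The least such $\m$ is its \emph{spectral genus}. Circles have genus $0$, and Wegner's curves have genus $1$, by \cite{BLPT}. Our first result concerns {\bf (II)}.

\begin{theorem}\label{th:A}
There is a set $\mathcal N\subset(0,1)$ of Lebesgue measure zero with the following property. If $\rho\notin\mathcal N$, then every bicycle curve with rotation number $\rho$ is real analytic, and its curvature is an algebro-geometric potential of the mKdV hierarchy. The spectral genus is bounded in terms of $\rho$ and of an upper bound for $\|\kappa\|_{L^2}+1/\ell$.
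\end{theorem}

For {\bf (I)} we obtain a more precise answer. Let $\cP_\m$ be the affine space of triples $(X_1,X_2,X_3)$ of real polynomials in $\zeta$ such that $X_1$ is odd and monic of degree $2\m+1$, $X_2$ is odd of degree less than $2\m$, and $X_3$ is even of degree at most $2\m$. If $\kappa$ denotes the coefficient of $\zeta^{2\m}$ in $X_3$, then
\begin{equation}\label{kill}
X_1'=\kappa X_2,\qquad X_2'=\zeta X_3-\kappa X_1,\qquad X_3'=-\zeta X_2
\end{equation}
is an autonomous polynomial ODE on $\cP_\m$, where $'=d/ds$. It preserves the polynomial $Y=X_1^2+X_2^2+X_3^2$. The triples with a given $Y$ form a compact real algebraic variety, so the solutions are global. We write $\Iso(Y)$ for the \emph{isospectral family} formed by the corresponding functions $\kappa(s)$. For instance, $Y=\zeta^2+1$ gives the unit circle.

\begin{theorem}\label{th:B}
Let $\rho\in(0,1/2)$, and assume that $\rho$ is rational or that $\rho\notin\mathcal N$. Then there are finitely many polynomials $Y_1,\dots,Y_J$ such that the following are equivalent for a convex body $K\subset\R^2$ of perimeter $2\pi$:
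\begin{enumerate}
\item $K$ floats in every position with perimetral density $\rho$.
\item $\partial K$ is real analytic, and its curvature lies in $\Iso(Y_1)\cup\dots\cup\Iso(Y_J)$.
\end{enumerate}
\end{theorem}

No smoothness, symmetry or closeness to a disk is assumed. Both conclusions fail at $\rho=1/2$, by Auerbach's examples. The theorems leave {\bf (I)} and {\bf (II)} open on a null set of values of $\rho$, and their proofs do not compute $\mathcal N$ or the polynomials $Y_j$.

\subsection{Relation with Serrin's problem}
Cerezo, Fern\'andez and Mira \cite{CFM} proved that the ring domains and periodic bands on which Serrin's overdetermined problem is solvable come from algebro-geometric mKdV potentials; see \cite{HM} for later work on bands. They encode the domain by a harmonic function $\omega$ on a strip, with the boundary condition $2\omega_x=-\alpha e^{-\omega}-\beta e^{\omega}$. They show that each term of the hierarchy solves the linearized problem, and ellipticity then forces a linear relation. This scheme goes back to Pinkall and Sterling \cite{PS}.

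We take this idea from \cite{CFM}. It applies because flotation is a hyperbolic version of the same boundary problem. Indeed, if $\theta$ is the tangent angle of a bicycle curve, then $w(s,t)=\frac12(\theta(s+t)-\theta(s-t))$ satisfies, for some constant $\lambda$,
$$w_{tt}=w_{ss}\quad\text{in }|t|<\pi\rho,\qquad\quad w_t=\pm\lambda\sin w\quad\text{on }t=\pm\pi\rho.$$
What is lost is ellipticity. The linearized problem is governed by the small divisors $n\cos(n\pi\rho)-\mu\sin(n\pi\rho)$, where the number $\mu$ depends on the unknown curve. So a Diophantine condition on $\rho$ does not control them.

The main new point is that $\mu$ behaves as a critical value. Sard's theorem is false in infinite dimensions \cite{Ku}. However, for almost every $\rho$, solving the equation to a precision $L^{-1/2}$ involves only $(\log L)^{1-c}$ free variables. This is few enough for the bounds of real algebraic geometry to confine $\mu$ to $L^{o(1)}$ short intervals, and then the resonances can be avoided for all curves at once.

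Several other tools come from earlier work. The relation of the bicycle correspondence with Darboux transformations and with integrable flows of curves is established in \cite{BLPT,Ta2}. The separation of small divisors is used as in Craig and Wayne \cite{CW}. Estimating critical values by polynomial approximation is Yomdin's method \cite{Yo}. The rational case follows the periodic dressing chains of Veselov and Shabat \cite{VS}, and Section \ref{sec:rigid} is modelled on the theory of period preserving deformations \cite{GS}.

\subsection{Organization of the paper}
Section \ref{sec:basic} derives the equations and the critical value property of $\mu$. In Section \ref{sec:kdv} we construct the Jacobi fields and treat rational rotation numbers. Section \ref{sec:hypo} gives a substitute for ellipticity, and Section \ref{sec:sard} contains the Sard theorem. These are combined in Section \ref{sec:A} to prove Theorem \ref{th:A}. Section \ref{sec:iso} studies isospectral families, and Section \ref{sec:B} proves Theorem \ref{th:B}. Some questions are collected in Section \ref{sec:open}.

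\section{Floating bodies and bicycle curves}\label{sec:basic}

\subsection{Basic formulas}
We identify $\R^2$ with $\Cx$. For a $2\pi$-periodic function $f$, we denote by $\av f$ its mean, by $\hat f_n$ its Fourier coefficients and by $\|f\|_t$ its $H^t$ norm, with $\|f\|_0^2=\av{|f|^2}$. We put $\ep=\pi\rho$ and, for any function on $\R$,
$$f_\pm(s)=f(s\pm\ep),\qquad\cC f=\tfrac12(f_++f_-),\qquad\cS f=\tfrac12(f_+-f_-).$$
On periodic functions, $\cC$ and $\cS$ are the Fourier multipliers $\cos n\ep$ and $i\sin n\ep$.

Let $\gamma$ be a bicycle curve. Write $\gamma'=e^{i\theta}$, with $\theta=ks+v$, $k\in\Z$ and $v\in H^1$ periodic. Set
$$\phi=\cC\theta,\qquad\alpha=\cS\theta.$$
The vector $\gamma'_+-\gamma'_-$ is orthogonal to the chord $\gamma_+-\gamma_-$, and $\gamma'_++\gamma'_-$ is parallel to it. So the vectors $\gamma_\pm'=e^{i(\phi\pm\alpha)}$ are mirror images with respect to the chord, and
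\begin{equation}\label{chord}
\lambda\,\cS\gamma=e^{i\phi},\qquad\lambda=\pm2/\ell.
\end{equation}
Conversely, a closed curve that satisfies \eqref{chord} for some constant $\lambda$ is a bicycle curve. The derivative of \eqref{chord} is equivalent to
\begin{equation}\label{sine}
\cC\kappa=\lambda\sin\alpha;
\end{equation}
compare \cite{Ta1}. We denote
$$W=\lambda\cos\alpha,\qquad\mu=\av W,\qquad V=W-\mu,$$
and call $\mu$ the \emph{exponent} of $\gamma$. For an integer $R\ge1$, we let $\cB_R(\rho)$ be the set of bicycle curves with rotation number $\rho$ such that $\|\kappa\|_0\le R$ and $|\lambda|\le R$. On this set $|k|\le R$ and $|\mu|\le R$.

\subsection{The convex case}
The first assertion below is classical \cite{Au}. We give the argument because we do not assume any regularity.

\begin{lemma}\label{lem:convex}
Let $K$ be a convex body of perimeter $2\pi$ that floats in every position. Then $\partial K$ is a bicycle curve whose rotation number is the perimetral density $\rho$. If $\rho<1/2$, then
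$$\frac1\ep\le\lambda\le\frac1{\ep\cos\ep},\qquad0\le\kappa\le2\lambda,\qquad\mu\ge\lambda(1-2\rho)^2.$$
\end{lemma}

\begin{proof}
For $u=e^{i\phi}$, consider the chord with direction $u$ that has on its right a cap of area $A=\delta|K|$. Let $x_\pm=x\pm\ell u/2$ be its endpoints and $B$ the centroid of the cap. These chords cross $\partial K$ at angles bounded away from zero, so $x_\pm$ are Lipschitz functions of $\phi$. Differentiating the area and the moment of the cap gives Dupin's formulas
$$\frac{dx}{d\phi}\parallel u,\qquad\frac{dB}{d\phi}=\frac{\ell^3}{12A}\,u.$$
Let $O$ be the centroid of $K$. By hypothesis $B-O=c(\phi)\,iu$ with $c$ real. The second formula shows that $c$ is constant, and then that $\ell$ is constant. By the first one, the vectors $dx_\pm/d\phi$ are mirror images with respect to $u$, and have length at least $\ell/2$. So the arc from $x_-$ to $x_+$ has a constant length $2\ep$, we can write $x_\pm=\gamma(s\pm\ep)$, and $0\le d\phi/ds\le2/\ell=:\lambda$. The tangent angle $\theta$ is non-decreasing and satisfies $\theta_++\theta_-=2\phi$ almost everywhere. Hence $\theta$ is Lipschitz, $0\le\kappa\le2\lambda$, and \eqref{chord} holds.

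Assume $\rho<1/2$. As $\av\alpha=\ep$, there is $s_0$ with $\alpha(s_0)=\ep$. Then $|\theta-\phi(s_0)|\le\ep$ on $[s_0-\ep,s_0+\ep]$, so $2\ep\cos\ep\le\ell\le2\ep$. Finally, $\alpha\ge0$, and the function $z=\alpha_++\alpha_-=\frac12\int_{s-2\ep}^{s+2\ep}\kappa$ has values in $[0,\pi]$ and mean $2\ep$. Therefore
$$\tfrac12(\cos\alpha_++\cos\alpha_-)\ge\cos^2(z/2)\ge(1-z/\pi)^2,$$
and Jensen's inequality gives the bound for $\mu$.
\end{proof}

The converse is proved in Lemma \ref{lem:converse}.

\subsection{The exponent as a critical value}
Fix $\ep$ and $k$. For any pair $x=(v,\lambda)$ with $v$ continuous and periodic, we define $\theta,\phi,\alpha,W,V$ and $\mu(x)$ by the formulas above. Let $\cK$ be the Fourier multiplier equal to $\sin(n\ep)/n$ for $n\ne0$ and to $0$ for $n=0$, and put
$$\cF(x)=e^{i\phi}-\lambda\,\cK e^{i\theta}.$$
By \eqref{chord}, $\cF$ vanishes on bicycle curves.

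\begin{lemma}\label{lem:two}
For any two real pairs $x_j=(v_j,\lambda_j)$,
$$|\mu(x_1)-\mu(x_2)|\le(|\lambda_1|+|\lambda_2|)\left(\|v_1-v_2\|_0^2+\|\cF(x_1)\|_0+\|\cF(x_2)\|_0\right).$$
In particular, $\mu$ is constant along any smooth path of bicycle curves with fixed rotation number.
\end{lemma}

\begin{proof}
Write $(f,g)=\Re\av{f\bar g}$. Since $We^{i\phi}=\lambda\,\cC e^{i\theta}$, we have
$$\big(W_1e^{i\phi_1},\,e^{i\phi_2}-\cF(x_2)\big)=\lambda_1\lambda_2\big(\cC e^{i\theta_1},\cK e^{i\theta_2}\big).$$
The right side is symmetric in the two indices, because $\cC$ and $\cK$ are real multipliers. Hence
$$\big|\av{(W_1-W_2)\cos(\phi_1-\phi_2)}\big|\le|\lambda_1|\,\|\cF(x_2)\|_0+|\lambda_2|\,\|\cF(x_1)\|_0.$$
It remains to use $0\le1-\cos(\phi_1-\phi_2)\le|\cC(v_1-v_2)|^2$.
\end{proof}

\section{Bicycle curves and the mKdV hierarchy}\label{sec:kdv}

\subsection{The recursion and Killing fields}\label{sec:rec}
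We use quaternions whose coefficients depend on a real, complex or formal parameter $\zeta$. From now on, when applied to quaternions, the symbols $\Re$, $\Im$ and the bar denote the scalar part, the vector part and quaternionic conjugation. We write $|X|^2=X\bar X$, which is holomorphic in the coefficients. Given a function $\kappa$, put
$$U=\tfrac12(\zeta\qi+\kappa\qk),\qquad\Xi=X_1\qi+X_2\qj+X_3\qk.$$
Then \eqref{kill} reads $\Xi'=[\Xi,U]$. A solution with values in some $\cP_\m$ is called a \emph{Killing field} of $\kappa$.

For smooth $\kappa$ there is a unique formal series $\hat\Xi=\qi+O(\zeta^{-1})$ that solves \eqref{kill} with $|\hat\Xi|^2=1$. Indeed, the last two equations of \eqref{kill} and $X_1=(1-X_2^2-X_3^2)^{1/2}$ determine the coefficients recursively, and they imply the first equation. One obtains
$$\hat\Xi=\sum_{j\ge0}\left(P_j\zeta^{-2j}\,\qi-Q_j'\zeta^{-2j-2}\,\qj+Q_j\zeta^{-2j-1}\,\qk\right),$$
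where $P_j,Q_j$ are differential polynomials in $\kappa$ that satisfy
\begin{equation}\label{rec}
P_0=1,\qquad Q_0=\kappa,\qquad P_{j+1}'=-\kappa Q_j',\qquad Q_{j+1}=-Q_j''+\kappa P_{j+1}.
\end{equation}
The $Q_j$ form the mKdV hierarchy. As $Q_j=(-1)^j\kappa^{(2j)}+$ terms of lower order, any solution of \eqref{ag} is real analytic.

Let $\Xi_j$ be the polynomial part of $\zeta^{2j+1}\hat\Xi$. By \eqref{rec}, $\Xi_j'-[\Xi_j,U]=Q_j'\qk$. So, if \eqref{ag} holds, then
\begin{equation}\label{agkill}
\Xi=\Xi_\m+\sum_{j<\m}c_j\Xi_j
\end{equation}
is a Killing field in $\cP_\m$. Conversely, a Killing field $\Xi$ in $\cP_\m$ solves a polynomial ODE, so it is real analytic. The uniqueness of $\hat\Xi$ gives
\begin{equation}\label{sqrt}
\Xi=\sqrt Y\,\hat\Xi,\qquad Y=|\Xi|^2,\qquad\sqrt Y=\zeta^{2\m+1}+\cdots,
\end{equation}
and the coefficient of $\zeta^{-1}\qj$ in \eqref{sqrt} is the derivative of a relation \eqref{ag}.

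\subsection{A hierarchy of Jacobi fields}
Linearizing \eqref{sine} with respect to $\theta$ leads to the next notion.

\begin{definition}
A \emph{Jacobi field} of a bicycle curve is a real periodic function $f\in L^2$ such that $(\cC f)'=W\,\cS f$ in the sense of distributions.
\end{definition}

Constants are Jacobi fields. So is $\kappa$, by differentiation of \eqref{sine}. To obtain more of them, consider
$$G=\lambda e^{\alpha\qk}+\zeta\qi=W+g,\qquad g=\zeta\qi+\lambda\sin\alpha\,\qk,\qquad|G|^2=\lambda^2+\zeta^2.$$
For any $\theta$ we have $2U_\pm=g+(\cC\kappa-\lambda\sin\alpha\pm\alpha')\qk$. Since $G$ commutes with $g$, it follows that \eqref{sine} is equivalent to
\begin{equation}\label{gauge}
G'=GU_+-U_-G.
\end{equation}

\begin{proposition}\label{pro:jacobi}
On a smooth bicycle curve, $\hat\Xi_-G=G\,\hat\Xi_+$, and every $Q_j[\kappa]$ is a Jacobi field.
\end{proposition}

\begin{proof}
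By \eqref{gauge}, the series $G^{-1}\hat\Xi_-G=\qi+O(\zeta^{-1})$ solves \eqref{kill} for $\kappa_+$. It has norm one, so it equals $\hat\Xi_+$. The vector part of $G\,\hat\Xi_+-\hat\Xi_-G=0$ gives $W\,\cS\hat\Xi+g\times\cC\hat\Xi=0$. The $\qk$-component of this equation is $W\,\cS\hat X_3+\zeta\,\cC\hat X_2=0$. Since $\zeta\hat X_2=-\hat X_3'$, each coefficient of $\hat X_3$ is a Jacobi field.
\end{proof}

\subsection{Rational rotation numbers}
In what follows we write $H(s)=G(s+\ep)$, so that \eqref{gauge} becomes
\begin{equation}\label{gaugeH}
H'=H\,U(\cdot+2\ep)-UH.
\end{equation}
Conjugation by $\qk$ acts on $U$, on $H$ and on $\cP_\m$ as the change $\zeta\mapsto-\zeta$.

\begin{proposition}\label{pro:rat}
Let $\rho$ be rational with denominator $q$, and let $\gamma\in\cB_R(\rho)$ have $\mu\ne0$. Then $\kappa$ has a Killing field in $\cP_\m$, with $\m=\lfloor(q-1)/2\rfloor$, whose coefficients are bounded in terms of $q$, $R$ and $1/|\mu|$.
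\end{proposition}

\begin{proof}
By \eqref{gaugeH}, the product $\Theta(s)=H(s)H(s+2\ep)\cdots H(s+2(q-1)\ep)$ satisfies $\Theta'=[\Theta,U]$. So the components $X_j$ of $\Im\Theta$ solve \eqref{kill}. Here $X_1,X_2$ are odd and $X_3$ is even. The leading term of $\Theta$ is $(\zeta\qi)^q$, so $\deg X_1\le2\m+1$ and $\deg X_3\le2\m$. Now \eqref{kill} shows that $\deg X_2<2\m$, that the coefficient $c$ of $\zeta^{2\m+1}$ in $X_1$ is constant, and that the coefficient of $\zeta^{2\m}$ in $X_3$ is $c\kappa$. If $q$ is odd, $c=\pm1$. If $q$ is even, $\pm c$ is a sum of $q$ translates of $W$, and taking means gives $c=\pm q\mu$. The required field is $c^{-1}\Im\Theta$.
\end{proof}

\section{Jacobi fields in the absence of resonances}\label{sec:hypo}

In Fourier terms, the Jacobi equation is
\begin{equation}\label{fourier}
iD_n\hat f_n=\widehat{(V\cS f)}_n,\qquad D_n=D_n(\rho,\mu):=n\cos n\ep-\mu\sin n\ep.
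\end{equation}
Note that $\hat V_0=0$ and $D_{-n}=-D_n$. Almost every $\rho$ satisfies, for all large $R$, the Diophantine condition
\begin{equation}\label{DC}
|\sin j\ep|\ge R^{-1}j^{-2}\qquad\text{for all }j\ge1.
\end{equation}
This condition keeps the small divisors apart. Indeed, $|\sin(n-n')\ep|\le|\cos n\ep|+|\cos n'\ep|$. So, if \eqref{DC} holds and $|\mu|\le R$, there are constants $c,C>0$ depending only on $R$ such that
\begin{equation}\label{sep}
\max(|D_n|,|D_{n'}|)\ge c|n|^{1/2}\qquad\text{if }|n|\ge C\text{ and }0<|n-n'|\le|n|^{1/4}.
\end{equation}
We fix from now on $\sigma=1/50$.

\begin{proposition}\label{pro:hypo}
Assume \eqref{DC}. Let $\gamma\in\cB_R(\rho)$, and suppose that its exponent satisfies
\begin{equation}\label{nonres}
|D_n(\rho,\mu)|\ge|n|^{-\sigma}\qquad\text{for all }|n|>n_0.
\end{equation}
Then every Jacobi field $f$, and in particular $\kappa$, is smooth and satisfies $\|f\|_t\le C_t\|f\|_0$ for all $t\ge0$. The space of Jacobi fields has dimension at most $C$. The constants depend only on $R$, $n_0$ and, in the case of $C_t$, on $t$.
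\end{proposition}

\begin{proof}
Enlarge $n_0$ so that \eqref{sep} applies when $|n|>n_0$. We claim that
\begin{equation}\label{pair}
\frac{|n|^\sigma}{|D_n||D_{n'}|}\le C|n-n'|^{1/4}\qquad\text{if }n\ne n'\text{ and }|n|,|n'|>n_0.
\end{equation}
Put $j=|n-n'|$. If $j\le|n|^{1/4}$, the left side is at most $C|n|^{2\sigma-1/2}$, by \eqref{sep} and \eqref{nonres}. Otherwise $|n|,|n'|\le2j^4$, and it is at most $Cj^{12\sigma}$. This proves \eqref{pair}.

Suppose that $\kappa\in H^t$ for some $t\ge0$. Then $\|V\|_{t+1}$ is bounded in terms of $R$ and $\|\kappa\|_t$. Let $f\in H^t$ be a Jacobi field and put $f_1=V\cS f$, so that $\|f_1\|_t\le C\|f\|_t$. Let $\Pi_0$ be the projection on the modes $|n|\le n_0$. Let $\Gamma$ be the multiplier equal to $0$ on these modes and to $1/(iD_n)$ on the others. By \eqref{fourier}, $f=\Pi_0f+\Gamma f_1$. Substituting this identity into itself,
$$f=\Pi_0f+\Gamma V\cS\,\Pi_0f+\Gamma V\cS\,\Gamma f_1.$$
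The first two terms are bounded in $H^{t+1-\sigma}$ by $C\|f\|_0$. Call $f_2$ the third one. From \eqref{pair} and $\hat V_0=0$,
$$|n|^\sigma|(\hat f_2)_n|\le C\sum_j|j|^{1/4}|\hat V_j|\,|(\hat f_1)_{n-j}|.$$
By Cauchy--Schwarz, $\sum_j|j|^{t+1/4}|\hat V_j|\le C\|V\|_{t+1}$. So Young's inequality gives $\|f_2\|_{t+\sigma}\le C\|f_1\|_t$, and therefore $\|f\|_{t+\sigma}\le C\|f\|_t$.

This applies to $f=\kappa$. Starting at $t=0$ and iterating, we get all the stated estimates. Finally, $\|f\|_\sigma\le C\|f\|_0$ shows that a non-zero Jacobi field has a non-zero Fourier coefficient with $|n|\le C^{1/\sigma}$. This bounds the dimension.
\end{proof}

\section{A Sard theorem for the exponent}\label{sec:sard}

In this section $R$ is fixed, $L$ is a large integer, and
$$h=h(L):=(\log L)^{-1/40}.$$
The constants $C$, and the rate of the terms $o(1)$ as $L\to\infty$, depend only on $R$.

\subsection{Counting resonances}
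Let $\beta_n(\rho)=\pi n\big(\frac12-\{n\rho\}\big)$, where $\{\cdot\}$ is the fractional part. This is a piecewise affine function of $\rho$ with slope $-\pi n^2$, and
$$|D_n|=|n\sin(\beta_n/n)-\mu\cos(\beta_n/n)|.$$
Since $|\beta_n/n|\le\pi/2$, it follows that for $n\ge1$ and $|\mu|\le R$,
\begin{equation}\label{beta}
|D_n|\le1\quad\Longrightarrow\quad|\beta_n|\le4R\quad\text{and}\quad|\beta_n-\mu|\le|D_n|+Cn^{-2}.
\end{equation}

\begin{lemma}\label{lem:sparse}
Almost every $\rho$ satisfies, for all sufficiently large $L$,
\begin{equation}\label{sparse}
\#\{1\le n\le L:\ |D_n(\rho,\mu)|<h\}\le h^{1/9}\log L\qquad\text{for all }\mu\in[-R,R].
\end{equation}
\end{lemma}

\begin{proof}
We eliminate $\mu$ by counting pairs. For $b\in(0,1)$, let $\nu(\rho;L,b)$ be the number of pairs $1\le n<n'\le L$ such that
\begin{equation}\label{pairs}
|\beta_n|\le4R,\qquad|\beta_{n'}|\le4R,\qquad|\beta_n-\beta_{n'}|\le4b.
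\end{equation}
Fix $n<n'$, and put $e=\gcd(n,n')$, $j=\lfloor n\rho\rfloor$ and $j'=\lfloor n'\rho\rfloor$. If \eqref{pairs} holds, then
$$|(2j+1)n'-(2j'+1)n|=\frac{2nn'}\pi\left|\frac{\beta_n}{n^2}-\frac{\beta_{n'}}{n'^2}\right|\le C\,\frac{n'}n.$$
The integer $(2j+1)n'-(2j'+1)n$ is a multiple of $e$, and each of its values is taken by at most $e$ pairs $(j,j')$. So at most $Cn'/n+e$ pairs $(j,j')$ occur. For each of them, \eqref{pairs} confines $\rho$ to an interval of length at most
$$C\min\left(\frac1{n'^2},\frac b{n'^2-n^2}\right)\le\frac{Cb^{1/2}}{n'^{3/2}(n'-n)^{1/2}}.$$
Let ${\rm d}(n')$ be the number of divisors of $n'$. Then
$$\sum_{n<n'}\frac{n'/n}{(n'-n)^{1/2}}\le Cn'^{1/2}\log n',\qquad\sum_{n<n'}\frac{\gcd(n,n')}{(n'-n)^{1/2}}\le2n'^{1/2}\,{\rm d}(n').$$
Summing over $n'\le L$, we obtain $\int_0^1\nu(\rho;L,b)\,d\rho\le Cb^{1/2}(\log L)^2$.

Put $L_i=\exp(2^i)$ and $h_i=h(L_i)=2^{-i/40}$. By Markov's inequality and the Borel--Cantelli lemma, almost every $\rho$ satisfies $\nu(\rho;L_{i+1},h_i)\le h_i^{1/4}4^i$ for all large $i$. Let $L_i\le L<L_{i+1}$, so that $h\le h_i\le2h$. By \eqref{beta}, any two integers of $[1/h,L]$ counted in \eqref{sparse} satisfy \eqref{pairs} with $b=h_i$. So the left side of \eqref{sparse} is at most $1/h+1+Ch^{1/8}\log L$, which is less than $h^{1/9}\log L$ for large $L$.
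\end{proof}

\subsection{Covering the set of exponents}
We will use the following fact from real algebraic geometry. The bound on the number of components is due to Milnor \cite{Mi}. The bound on the diameter is a weak form of the main theorem of D'Acunto and Kurdyka \cite{DK}.

\begin{theorem}\label{th:alg}
There is an absolute constant $C_0$ with the following property. Let $\Sigma\subset\R^m$, $m\ge2$, be a regular level set of a real polynomial of degree at most $q$, with $q\ge2$. Assume that $\Sigma$ lies in a ball of radius $2$. Then $\Sigma$ has at most $(C_0q)^{C_0m}$ connected components, and any two points of one component can be joined in it by a path of length at most $(C_0q)^{C_0m}$.
\end{theorem}

\begin{proposition}\label{pro:sard}
Assume that $\rho_0$ satisfies \eqref{DC}, and that it satisfies \eqref{sparse} for the given $L$. Then the exponents of all the curves in
$$\bigcup_{|\rho-\rho_0|\le L^{-2}}\cB_R(\rho)$$
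can be covered by $L^{o(1)}$ intervals of length $L^{-1/5}$.
\end{proposition}

\begin{proof}
We may fix the turning number $k$, and rotate the curves so that $\av v=0$. In this proof $\cC,\cS,\cF,\mu(\cdot)$ and $D_n$ are those associated to $\ep_0=\pi\rho_0$. We use the Wiener algebra $\cA$, with norm $\|f\|=\sum|\hat f_n|$, and we put $\|(v,\lambda)\|=\|v\|+|\lambda|$. By Cauchy--Schwarz,
\begin{equation}\label{tail}
\sum_{|n|>m}|\hat f_n|\le Cm^{-1/2}\|f\|_1.
\end{equation}
The maps $\cF$, $\mu$ and $\lambda\sin\alpha$ extend holomorphically to complex pairs $x=(v,\lambda)\in\cA\times\Cx$. They are bounded on bounded sets, and so are their derivatives.

\medskip\noindent\emph{Step 1: truncation.}
Put $\eta=L^{-1/2}$ and $\cE(x)=k+(\cC v)'-\lambda\sin\alpha$. Let $\Pi_L$ be the projection on the modes $|n|\le L$. To each curve $\gamma$ of the statement we associate the pair $x=(\Pi_Lv,\lambda)$, and we call $\cX$ the set of these pairs. Then
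\begin{equation}\label{approx}
\|\Pi_L\cE(x)\|+\|\cF(x)\|+|\mu(x)-\mu_\gamma|\le C\eta,
\end{equation}
where $\mu_\gamma$ is the exponent of $\gamma$. Indeed, the three terms vanish before truncating and replacing $\ep$ by $\ep_0$. By \eqref{tail}, these operations change $\theta,\phi,\alpha$ by $O(\eta)$ in $\cA$. They change $\cK$ by $O(L^{-2})$, and they change $\Pi_L(\cC v)'$ by at most $\pi L^{-2}\sum_{|n|\le L}n^2|\hat v_n|\le C\eta$.

The set $\cX$ is bounded in $H^1\times\R$. By \eqref{tail}, it lies within $h^5/10$ of a bounded set in a space of dimension $Ch^{-10}$. So it is covered by
$$\exp\big(Ch^{-10}\log(1/h)\big)=L^{o(1)}$$
balls of radius $h^5/2$ centered at points of $\cX$. We fix one such center $x_*$, and we compute $V$ and $D_n$ at $x_*$. Note that $\|V\|_1\le C$ and $|\mu(x_*)|\le R$.

\medskip\noindent\emph{Step 2: elimination of the non-resonant modes.}
Let $n_1=h^{-20}$, and let $\Pi$ be the projection on the modes with $n_1<|n|\le L$ and $|D_n|\ge h$. Let $\Gamma$ be the multiplier equal to $1/(iD_n)$ on these modes and to $0$ on the others. On the range of $\Pi$, the derivative of $\Pi\cE$ at $x_*$ is
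$$\mathcal L=\Gamma^{-1}(1-\Gamma V\cS).$$
We have $\|\Gamma\|\le1/h$ and $\|V\cS\|\le C$. The norm of an operator on $\cA$ is the supremum of its absolute column sums. We split column $n$ of $\Gamma V\cS\,\Gamma$ at distance $|n|^{1/4}$ from the diagonal, and use $\hat V_0=0$, \eqref{sep} and \eqref{tail}. This gives
$$\|\Gamma V\cS\,\Gamma\|\le Ch^{-1}n_1^{-1/2}+Ch^{-2}n_1^{-1/8}\le Ch^{1/2}.$$
So $\|(\Gamma V\cS)^2\|\le1/2$ for large $L$. Hence $\mathcal L$ is invertible, and $\|\mathcal L^{-1}\|\le Ch^{-2}$.

Write $x=x_*+y+w$, where $w$ is in the range of $\Pi$, and $y$ consists of the variation of $\lambda$ and of the remaining modes with $0<|n|\le L$. By \eqref{sparse}, $y$ ranges over a space of dimension
\begin{equation}\label{dim}
d\le1+2n_1+2h^{1/9}\log L\le C(\log L)^{1-1/360}.
\end{equation}
The term $(\cC v)'$ is linear and diagonal. Thus $\partial_y\Pi\cE$ and the second derivatives of $\Pi\cE$ are bounded by $C$ for complex $y,w$ of norm at most $1$. It follows that, for $\|y\|\le h^5$, the map
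$$w\mapsto w-\mathcal L^{-1}\Pi\cE(x_*+y+w)$$
has Lipschitz constant at most $Ch^{1/2}$ on the ball $\|w\|\le h^{5/2}$, and that it moves the origin by at most $Ch^3$. So it has a unique fixed point $w(y)$ in that ball, which is holomorphic in $y$ and real for real $y$. By \eqref{approx}, each $x=x_*+y+w\in\cX$ with $\|x-x_*\|\le h^5/2$ satisfies
\begin{equation}\label{close}
\|w-w(y)\|\le Ch^{-2}\eta.
\end{equation}

\medskip\noindent\emph{Step 3: polynomial approximation.}
Take $\lambda$ and the sine and cosine coefficients as coordinates for $y$, and let $|y|$ be the Euclidean norm. Then $|y|\le\|y\|$ for real $y$, and $\|y\|\le d|y|$ for complex $y$. We cover the real ball $\|y\|\le h^5/2$ by $(Cd)^d=L^{o(1)}$ Euclidean balls of radius $r=h^5/(10d)$ centered in it. For one such center $y_0$, define
$$\Psi(z)=x_*+y+w(y),\qquad y=y_0+rz.$$
This map is holomorphic and bounded by $C$ on the complex ball $|z|<5$. So it is $C$-Lipschitz on $|z|\le2$. By Cauchy's estimates on complex lines through the origin, the Taylor polynomial $T$ of $\cF\circ\Psi$ of degree $q=\lceil\log L\rceil$ satisfies
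$$\|\cF(\Psi(z))-T(z)\|\le C2^{-q}\le C\eta\qquad\text{for }|z|\le2.$$
Put $\eta_1=h^{-3}\eta$, and consider on $\R^d\times\R$ the real polynomial
$$\eta_1^{-2}\|T(z)\|_0^2+|z|^2+t^2,$$
of degree at most $2q$. Let $\Sigma$ be its level set at a regular value in $[2,4]$. It lies in the ball of radius $2$.

Let $x\in\cX$ be as in \eqref{close}, with $y=y_0+rz$ and $|z|\le1$. By \eqref{approx} and \eqref{close}, for large $L$ we have $\|T(z)\|_0\le\eta_1$ and $|\mu(\Psi(z))-\mu_\gamma|\le\eta_1$. In particular, $(z,t)\in\Sigma$ for some $t$. So it remains to cover the values of $\mu\circ\Psi$ on $\Sigma$.

\medskip\noindent\emph{Step 4: oscillation of the exponent.}
By \eqref{dim}, the bound in Theorem \ref{th:alg} is
$$\Lambda:=(2C_0q)^{C_0(d+1)}\le\exp\big(C(\log L)^{1-1/360}\log\log L\big)=L^{o(1)}.$$
At every point of $\Sigma$ we have $\|\cF(\Psi(z))\|_0\le C\eta_1$. Join two points of one component of $\Sigma$ by a path of length at most $\Lambda$, and cut it into at most $1+\Lambda\eta_1^{-1/2}$ arcs of length at most $\eta_1^{1/2}$. By Lemma \ref{lem:two}, $\mu\circ\Psi$ changes by at most $C\eta_1$ between the ends of each arc. So its oscillation on the component is at most $C\Lambda\eta_1^{1/2}=L^{-1/4+o(1)}$.

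Therefore one interval of length $L^{-1/5}$ suffices for each choice of $k$, $x_*$, $y_0$ and a component of $\Sigma$. There are $L^{o(1)}$ such choices.
\end{proof}

\section{Proof of Theorem \ref{th:A}}\label{sec:A}

Fix $R$. Let $Z_L$ be the set of those $\rho$ that satisfy \eqref{DC} and \eqref{sparse}, and for which some curve in $\cB_R(\rho)$ has $|D_L(\rho,\mu)|<L^{-\sigma}$. By \eqref{beta}, $|\beta_L|\le4R$ on $Z_L$. So $Z_L$ is covered by $CL$ intervals $I$ of length at most $L^{-2}$, on each of which $\beta_L$ is affine with slope $-\pi L^2$.

Suppose that $I$ contains a point $\rho_0\in Z_L$. By Proposition \ref{pro:sard} and \eqref{beta}, the set $\beta_L(I\cap Z_L)$ is covered by $L^{o(1)}$ intervals of length $CL^{-\sigma}$. Thus $I\cap Z_L$ has outer measure at most $L^{-2-\sigma+o(1)}$, and $Z_L$ has outer measure at most $L^{-1-\sigma+o(1)}$. These numbers are summable, so almost every $\rho$ lies in only finitely many of the sets $Z_L$.

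We combine this with Lemma \ref{lem:sparse} and let $R$ run over the positive integers. We obtain a null set $\mathcal N$ such that every $\rho\notin\mathcal N$ has the following property.

\begin{enumerate}
\item[$(*)$] \emph{For all large $R$, condition \eqref{DC} holds, and there is $n_0=n_0(\rho,R)$ such that \eqref{nonres} holds for all curves in $\cB_R(\rho)$.}
\end{enumerate}

Let $\rho\notin\mathcal N$, and let $\gamma$ be a bicycle curve with rotation number $\rho$. It lies in $\cB_R(\rho)$ for all large $R$. By Proposition \ref{pro:hypo}, $\gamma$ is smooth, and the dimension of its space of Jacobi fields is bounded in terms of $\rho$ and $R$. By Proposition \ref{pro:jacobi}, this space contains $1,Q_0[\kappa],Q_1[\kappa],\dots$. So \eqref{ag} holds for some $\m$ bounded in the same way, and $\kappa$ is real analytic. \qed

\section{Isospectral families of bicycle curves}\label{sec:iso}

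\subsection{The two monodromies}
Let $\Phi(s,\zeta)$ solve $\Phi'=\Phi U$ with $\Phi(0)=1$. It is entire in $\zeta$, and $|\Phi|^2=1$. For a bicycle curve, \eqref{gaugeH} shows that $\Phi H$ and $\Phi(\cdot+2\ep)$ solve the same linear equation. So there are entire functions $M(\zeta)$, $N(\zeta)$ with
\begin{equation}\label{MN}
\Phi(s+2\pi)=M\Phi(s),\qquad\Phi(s)H(s)=N\Phi(s+2\ep).
\end{equation}
They commute, because $H$ is periodic. The \emph{discriminant} $\Delta=\Re M$ is an even function of $\zeta$. If $\Xi$ is a Killing field, then $\Phi\,\Xi\,\Phi^{-1}=\Xi(0)$. By \eqref{sqrt} and Proposition \ref{pro:jacobi}, $\Xi$ is periodic and $\Xi H=H\,\Xi(\cdot+2\ep)$. Hence $\Xi(0)$ commutes with $M$ and $N$.

We next expand at $\zeta=0$. Identify the plane with ${\rm span}(\qi,\qj)$, and normalize $\gamma(0)=0$, $\theta(0)=0$. The function $F=\Phi e^{-\theta\qk/2}$ solves $F'=\frac\zeta2F\gamma'$, so $F=1+\frac\zeta2\gamma+O(\zeta^2)$. If $u$ is the unit vector of angle $\phi(\ep)$, then
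\begin{equation}\label{sym}
M=F(2\pi)e^{\theta(2\pi)\qk/2},\qquad\bar N=\Phi(2\ep)\overline{H(0)}=F(2\ep)(\lambda-\zeta u).
\end{equation}
Thus the closing of $\gamma$ and $\gamma'$, and equation \eqref{chord} at $s=\ep$, are respectively equivalent to
\begin{equation}\label{closing}
M=\pm1+O(\zeta^2)\qquad\text{and}\qquad N=\lambda+O(\zeta^2).
\end{equation}

\begin{lemma}\label{lem:converse}
If a positively oriented bicycle curve with rotation number $\rho$ is the boundary of a convex body $K$, then $K$ floats in every position with perimetral density $\rho$. Moreover, $\Im M=-\frac12|K|\zeta^2\qk+O(\zeta^3)$.
\end{lemma}

\begin{proof}
Let $c$ be a closed path based at the origin that bounds, positively, a convex region of area $A$ and centroid $B$. With $da=\frac12\det(c,dc)$, we have the quaternionic identities
$$c\,dc=-\tfrac12d|c|^2+2\qk\,da,\qquad\oint|c|^2dc=2A\qk B,\qquad\oint a\,dc=-\oint c\,da=-\tfrac32AB.$$
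By iterated integration, the solution of $dF=\frac\zeta2F\,dc$ that starts at $1$ ends at
\begin{equation}\label{loop}
1+\tfrac12A\zeta^2\qk(1-\zeta B)+O(\zeta^4).
\end{equation}
Taking $c=\gamma$, we get $\Im M=-\frac12|K|\zeta^2\qk(1-\zeta O)+O(\zeta^4)$, where $O$ is the centroid of $K$. Now let $c$ be the boundary of the cap cut by the chord from $\gamma(0)$ to $\gamma(2\ep)$. Then \eqref{loop} equals $F(2\ep)e^{-\zeta u/\lambda}$, and \eqref{sym} gives
$$\Im\bar N=\tfrac12\lambda A\zeta^2\qk\left(1-\zeta\Big(B+\frac2{3\lambda^3A}\,\qk u\Big)\right)+O(\zeta^4).$$
The area $A$ is the same for all the chords, because their midpoints move along them. It is positive, since otherwise all the arcs would be straight. As $M$ and $N$ commute, their vector parts are parallel. So $O-B$ is a multiple of $\qk u$, which is orthogonal to the chord. The base point is arbitrary and the chords take all directions, so $K$ floats in every position.
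\end{proof}

\subsection{The bicycle condition is isospectral}
We say that a Killing field is \emph{reduced} if its three components have no common complex root. This does not depend on $s$.

\begin{proposition}\label{pro:iso}
Let $\Xi$ be a reduced Killing field of a bicycle curve with rotation number $\rho$, and let $Y=|\Xi|^2$. Then every element of $\Iso(Y)$ is the curvature of a bicycle curve with rotation number $\rho$.
\end{proposition}

\begin{proof}
As $\Xi(0)$ has no zeros and commutes with $M$ and $N$, we have
\begin{equation}\label{fe}
M=\Delta+f\,\Xi(0),\qquad N=b+e\,\Xi(0)
\end{equation}
for entire scalar functions $f,b,e$. By \eqref{closing}, $f$ and $e$ are $O(\zeta^2)$. Let $\tilde\Xi$ be another solution of \eqref{kill} in $\cP_\m$ with $|\tilde\Xi|^2=Y$, and let $\tilde\kappa,\tilde\Phi$ be associated to it. Define $\tilde M,\tilde N$ by replacing $\Xi$ with $\tilde\Xi$ in \eqref{fe}. They satisfy \eqref{closing}, and $|\tilde M|^2=1$.

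Near $\zeta=\infty$, put $\xi=\Xi/\sqrt Y$ and $T=\frac12(1-\qi\xi)=1+O(1/\zeta)$. Then $T\xi=\qi T$, so $\Psi=T(0)\Phi T^{-1}$ commutes with $\qi$. So does $\Psi^{-1}\Psi'=TUT^{-1}-T'T^{-1}$. The latter has leading term $\frac12\zeta\qi$. Its constant term lies in ${\rm span}(\qj,\qk)$, and therefore vanishes. The same holds for $\tilde\Psi$, and so $\tilde\Psi\Psi^{-1}=1+O(1/\zeta)$ for each $s$. Moreover,
$$T(0)NT(0)^{-1}=b+e\sqrt Y\,\qi=\tilde T(0)\tilde N\tilde T(0)^{-1},$$
and similarly for $M$. These expressions commute with $\Psi$ and $\tilde\Psi$. Comparing with \eqref{MN}, we get
$$\tilde\Phi(s)^{-1}\tilde M^{-1}\tilde\Phi(s+2\pi)=1+O(1/\zeta),\qquad\tilde\Phi(s)^{-1}\tilde N\tilde\Phi(s+2\ep)=\zeta\qi+O(1).$$

Both left sides are entire. By Liouville's theorem the first one is $1$, so $\tilde\kappa$ is periodic with monodromy $\tilde M$. The second one is $\zeta\qi$ plus its value at $\zeta=0$, which is $\lambda e^{\tilde\alpha(s+\ep)\qk}$. So \eqref{MN} holds for $\tilde\kappa$. This implies \eqref{gaugeH}, and hence \eqref{sine}. By \eqref{closing}, the curve with curvature $\tilde\kappa$ is closed and satisfies \eqref{chord} at one point. By \eqref{sine}, it satisfies \eqref{chord} everywhere.
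\end{proof}

\subsection{Rigidity of the discriminant}\label{sec:rigid}

\begin{proposition}\label{pro:rigid}
Let $t\mapsto(\Xi_t,\lambda_t)$ be a smooth path, where $\Xi_t$ is a Killing field in $\cP_\m$ of a bicycle curve with constant $\lambda_t$. Assume that the rotation number $\rho$ is fixed and that $\mu\ne0$. Then $\Delta$ does not depend on $t$.
\end{proposition}

\begin{proof}
\emph{Step 1: two Abelian integrals.}
Take $\zeta$ real and large. Put $\xi=\Xi/\sqrt Y$ and $H_1=H/|H|$. Locally in $(t,\zeta)$, we can write $M=e^{p\,\xi(0)}$ and $N/|N|=e^{r\,\xi(0)}$ with $p,r$ real and smooth. Let $\partial$ be either $\partial_1=\partial_t$ or $\partial_2=\partial_\zeta$. We differentiate \eqref{MN}, use $\partial\Phi\,\Phi^{-1}=\int_0^s\Phi\,\partial U\,\Phi^{-1}$, and take the scalar product with $\xi(0)$. This yields
$$\partial p=\int_0^{2\pi}\xi\cdot\partial U,\qquad\partial r=\big(\xi\cdot(\partial H_1H_1^{-1})\big)(s)-\int_s^{s+2\ep}\xi\cdot\partial U.$$
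Put $\chi=r+\rho p$, $a_j=\partial_jU$ and $x_j=\partial_jH_1H_1^{-1}=\Im(\partial_jH\,\bar H)/|H|^2$. Averaging in $s$,
\begin{equation}\label{dpdchi}
\partial_jp=2\pi\av{\xi\cdot a_j},\qquad\partial_j\chi=\av{\xi\cdot x_j}.
\end{equation}
In particular,
\begin{equation}\label{ratio}
p_\zeta=\frac{\pi\av{X_1}}{\sqrt Y},\qquad\varrho:=\frac{\chi_\zeta}{p_\zeta}=\frac{\av{W_+X_1+\lambda\sin(\alpha_+)X_2}}{\pi(\lambda^2+\zeta^2)\av{X_1}}=\frac\mu{\pi\zeta^2}+O(\zeta^{-4}).
\end{equation}
So $\varrho$ is a non-constant rational function of $E=\zeta^2$.

\medskip\noindent\emph{Step 2: $dp\wedge d\chi=0$.}
Fix $t_0$. Since $p_\zeta\neq0$, we can work near a point $(t_0,\zeta_0)$ where $M\ne\pm1$. On periodic functions with values in ${\rm span}(\qi,\qj,\qk)$, consider the operators
$$\nabla Z=Z'+[U,Z],\qquad\tau Z=H_1\,Z(\cdot+2\ep)\,H_1^{-1}.$$
The first is skew-adjoint, with kernel $\R\xi$. The second is orthogonal, fixes $\xi$, and commutes with $\nabla$ by \eqref{gaugeH}. Differentiating \eqref{gaugeH} gives $(\tau-1)a_j=\nabla x_j$. By the Fredholm alternative and \eqref{dpdchi}, there are periodic functions $Z_j$ with
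$$a_j=\nabla Z_j+\frac{\partial_jp}{2\pi}\,\xi,\qquad\text{and then}\qquad x_j=(\tau-1)Z_j+(\partial_j\chi)\,\xi.$$
The operator $(\tau-1)^*(\tau+1)\nabla=(\tau^{-1}-\tau)\nabla$ is symmetric. Hence
$$\av{x_1\cdot(1+\tau)a_2}-\av{x_2\cdot(1+\tau)a_1}=\frac1\pi(\chi_tp_\zeta-\chi_\zeta p_t).$$
The second term on the left vanishes, because $a_1$ is a multiple of $\qk$, while $\qi\bar H$ and $\bar H\qi$ have no $\qk$-component. As $a_2=\qi/2$, the first term is
$$\frac{\av{\qi\cdot\Im(\partial_t H\,\bar H+\bar H\,\partial_t H)}}{2|H|^2}=-\frac{\zeta\,\partial_t\mu}{\lambda^2+\zeta^2},$$
which is zero by Lemma \ref{lem:two}. Thus, locally, $\chi=\psi(p)$ for a function $\psi$ that does not depend on $t$.

\medskip\noindent\emph{Step 3: recovering $E$.}
Fix $t$. By \eqref{ratio}, $dp^2$ is a rational quadratic differential in $E$, asymptotic to $\pi^2dE^2/(4E)$. So it has a pole of order $3$ at infinity. Its other poles are simple, since $dp^2=d\Delta^2/(1-\Delta^2)$ and $\Delta$ is entire in $E$.

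Consider the rational function $\varsigma=(d\varrho/dp)^2\not\equiv0$. By L\"uroth's theorem, $\Cx(\varrho,\varsigma)=\Cx(w)$ for some rational function $w(E)$. Then $dp^2=d\varrho^2/\varsigma$ is the pullback by $w$ of a rational quadratic differential. Let $j$ be the pole order of the latter at $w(\infty)$. At a preimage of $w(\infty)$ of multiplicity $m$, the pullback has pole order $m(j-2)+2$. Hence $j=3$, and $\infty$ is the only preimage, with multiplicity one. So $w$ has degree one, and $E\in\Cx(\varrho,\varsigma)$.

For $t$ near $t_0$, define a local diffeomorphism $E\mapsto E^*$ by $p(t,E)=p(t_0,E^*)$. By Step 2, it preserves $\varrho=\psi'(p)$ and $\varsigma=\psi''(p)^2$. So both this map and its inverse are rational, and it is a M\"obius transformation. It also preserves $dp^2$, and the behavior of $dp^2$ at infinity forces $E^*=E+c(t)$. Here $c$ is continuous and $c(t_0)=0$. Thus $\Delta(t,E)=\Delta(t_0,E+c(t))$. By \eqref{closing}, $c(t)$ is a zero of the non-constant entire function $1-\Delta(t_0,\cdot)^2$. Therefore $c\equiv0$.
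\end{proof}

\section{Proof of Theorem \ref{th:B}}\label{sec:B}

Let $\rho$ be as in the statement, and let $\mathfrak K$ be the set of convex bodies of perimeter $2\pi$ that satisfy item (1). By Lemma \ref{lem:convex}, their boundaries lie in a fixed $\cB_R(\rho)$, and their exponents have a positive lower bound.

\medskip\noindent{\bf Claim:} \emph{each $K\in\mathfrak K$ has a Killing field whose degree and coefficients are bounded in terms of $\rho$.}

\medskip
For rational $\rho$ this is Proposition \ref{pro:rat}. Let $\rho\notin\mathcal N$. The spectral genus $\m$ is bounded, by Theorem \ref{th:A}. By $(*)$ and Proposition \ref{pro:hypo}, so is each derivative of $\kappa$. In view of \eqref{agkill}, we only need to bound the constants $c_j$ in \eqref{ag}.

The space $\mathcal V={\rm span}(Q_0',\dots,Q_{\m-1}')$ has dimension $\m$ and contains $Q_\m'$. Its elements are derivatives of Jacobi fields of zero mean. So Proposition \ref{pro:hypo} gives $\|f\|_2\le C\|f\|_0$ for $f\in\mathcal V$. Define
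$$\mathcal Rf=-f''-\big(\kappa\,\partial^{-1}(\kappa f)\big)',$$
where $\partial^{-1}$ is the primitive of zero mean. By \eqref{rec}, $\mathcal RQ_j'=Q_{j+1}'-\av{P_{j+1}}Q_0'$. So $\mathcal R$ is an endomorphism of $\mathcal V$ of norm at most $C$, and its characteristic polynomial has bounded coefficients. Also, $\mathcal R^jQ_0'$ equals $Q_j'$ plus a combination of $Q_0',\dots,Q_{j-1}'$ with bounded coefficients. Applying the Cayley--Hamilton identity to $Q_0'$, we obtain \eqref{ag} with bounded $c_j$. This proves the claim.

\medskip
Fix $\m$. For $(\Xi(0),\lambda)\in\cP_\m\times\R$, solve \eqref{kill} and put $\theta=\int_0^s\kappa$ and $\gamma=\int_0^se^{i\theta}$. The equations
$$\Xi(2\pi)=\Xi(0),\qquad\theta(2\pi)=2\pi,\qquad\gamma(2\pi)=0,\qquad\int_0^{2\pi}|\lambda\,\cS\gamma-e^{i\phi}|^2\,ds=0$$
define a real analytic subset of $\cP_\m\times\R$, whose points are bicycle curves with rotation number $\rho$. Such a set is a locally finite union of connected analytic submanifolds (see \cite{BM}). By the claim, finitely many of these submanifolds, for finitely many $\m$, account for all of $\mathfrak K$. On each of them $\mu$ is a positive constant, by Lemma \ref{lem:two}, and so $\Delta$ is constant, by Proposition \ref{pro:rigid}. Hence the bodies of $\mathfrak K$ have only finitely many discriminants.

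Take $K\in\mathfrak K$, with the Killing field $\Xi$ of the claim. Let $d(\zeta)$ be the monic greatest common divisor of $X_1,X_2,X_3$. It is real, independent of $s$, and either even or odd. Since $\Xi(0)$ is parallel to $\Im M$, Lemma \ref{lem:converse} shows that $d$ vanishes at $\zeta=0$ to the same order as the even polynomial $X_3$. So $d$ is even, and $\Xi/d$ is a reduced Killing field. Let $Y=|\Xi/d|^2$. Its degree and its roots are bounded, because it divides the monic polynomial $|\Xi|^2$. By \eqref{fe}, its roots are zeros of $1-\Delta^2$. This leaves finitely many possibilities $Y_1,\dots,Y_J$ for $Y$ as $K$ ranges over $\mathfrak K$, and we keep only those that occur. Thus (1) implies (2).

Conversely, assume (2). By Proposition \ref{pro:iso}, $\partial K$ is a bicycle curve with rotation number $\rho$. By Lemma \ref{lem:converse}, (1) holds. \qed

\section{Concluding remarks and open problems}\label{sec:open}

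Our results are stated in terms of the perimetral density, as are those of \cite{AKZ1,AKZ2,BMO,Ta1}. They do not imply the corresponding statements for almost every area density $\delta$. For that one would have to show that the floating bodies with $\rho\in\mathcal N$ realize only a null set of values of $\delta$, and we have not proved this.

The proof of Theorem \ref{th:A} discards the rotation numbers that fail Lemma \ref{lem:sparse}, and it gives no bound for the Hausdorff dimension of the exceptional set. It does not decide the question for any given irrational number either. \emph{Is every bicycle curve with irrational algebraic rotation number algebro-geometric?}

The number $J$ in Theorem \ref{th:B} comes from a compactness argument. For rational $\rho$, Proposition \ref{pro:rat} bounds the genus explicitly, and one may ask for an algorithm that lists the polynomials $Y_j$.

Finally, bicycle curves can be defined in $\R^3$, where the filament hierarchy takes the place of mKdV \cite{BLPT}. The symmetry behind Lemma \ref{lem:two} is not particular to the plane, which suggests asking whether Theorem \ref{th:A} also holds for space curves.

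\end{document}
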